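\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{para}[thm]{}
\newtheorem{step}{Step}
\newtheorem{case}{Case}
\numberwithin{equation}{thm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\pr}{pr}

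\title[Pluricanonical representations]
{On finiteness of pluricanonical representations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the birational automorphism group of a smooth projective
variety over an algebraically closed field of characteristic $p>0$ acts on
its pluricanonical forms through a finite group. There is no restriction on
$p$ or on the dimension. We also prove the finiteness of
$B$-representations for projective log canonical pairs which have a log
resolution.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

In the 1970s, Nakamura--Ueno and Deligne proved that the birational
automorphism group of a complex projective manifold $X$ has finite image in
$\GL(H^0(X,mK_X))$ (\cite{NU}, \cite[Theorem 14.10]{U}). Fujino conjectured
a version for pairs, the finiteness of $B$-representations, in his work on
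abundance for semi-log canonical varieties \cite{F}. After work of Gongyo
\cite{G}, it was proved over $\mathbb C$, for log canonical pairs with
semi-ample log canonical divisor, by Fujino--Gongyo and Hacon--Xu
(\cite{FG}, \cite{HX}). Do these theorems hold in positive characteristic?
Low-dimensional cases appear in the gluing theory of surfaces and
threefolds (cf.\ \cite{Ta}, \cite{P}). As far as we know, the question has
been open in higher dimension, even for smooth varieties without boundary.
We answer it in the following form.

\begin{thm}[Section \ref{sec-main}]\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$
be a smooth projective variety over $k$, let $D$ be a reduced simple normal
crossing divisor on $X$, and let $m\geq 1$. For any subspace
$V\subseteq H^0(X,m(K_X+D))$, the group
\[
\{g\in\Bir(X)\mid g^*V=V\}
\]
has finite image in $\GL(V)$.
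\end{thm}

Here $V$ is viewed as a space of rational pluricanonical forms, and $g$ is
not required to preserve $D$. The analogues of the two theorems above are
special cases.

\begin{cor}[Section \ref{sec-app}]\label{cor-NU}
Let $X$ be a smooth projective variety over $k$. Then $\Bir(X)$ acts on the
ring $\bigoplus_{m\geq0}H^0(X,mK_X)$ through a finite group.
\end{cor}

\begin{cor}[Section \ref{sec-app}]\label{cor-B}
Let $(X,\Delta)$ be a projective log canonical pair over $k$, and let
$m\geq1$ be such that $m(K_X+\Delta)$ is Cartier. Assume that $\dim X\leq3$,
or more generally that $(X,\Delta)$ has a projective log resolution. Then
the group of $B$-birational self-maps of $(X,\Delta)$ has finite image in
$\GL(H^0(X,m(K_X+\Delta)))$.
\end{cor}

We make no positivity assumption on $K_X+\Delta$, and we do not use the
minimal model program. We do need a smooth model: in dimension at least
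four, its existence remains a hypothesis.

The method also gives a statement which is false in characteristic zero, as
the action of $\mathrm{SL}_2(\mathbb Z)$ on the square of an elliptic curve
shows.

\begin{thm}[Theorem \ref{simple-case}]\label{tensor}
Let $X$ be a smooth projective variety over $k$ with $\kappa(X)\geq0$. Then,
for every $r\geq 1$, the group $\Bir(X)$ has finite image in
$\GL(H^0(X,(\Omega^1_X)^{\otimes r}))$.
\end{thm}

\begin{para}[Outline of the proof]
Over $\mathbb C$, one shows that the eigenvalues of $g^*$ are roots of unity
of bounded order, by integration and by using the Betti cohomology of cyclic
covers. Burnside's theorem then gives finiteness. In characteristic $p$ these
covers may be inseparable, and Burnside's theorem fails, since
$\GL_2(k)$ contains infinite groups of exponent $p$.

We instead choose a finitely generated field of definition $k_0$ of $X$,
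and bound the degree and the height of the matrix of $g^*$ over $k_0$.

The degree is bounded in Section \ref{sec-degree}. Only finitely many
divisors are ever contracted by the maps $g$, and line bundles on their
complement have finite-dimensional spaces of sections. Using this, we turn
each $g$ into an isomorphism between two polarized varieties defined over
$k_0$, of which the second is independent of $g$. Such isomorphisms form a
torsor under one fixed group scheme. Keeping its non-reduced structure bounds
the inseparable degree along with the separable one.

The height is bounded in Section \ref{sec-height}, by means of a
birationally invariant lattice of forms at each place of $k_0$. In
characteristic $p$ there are no archimedean places, so these lattices
suffice. In Section \ref{sec-main} we deal with logarithmic poles by taking
residues and inducting on the dimension.
\end{para}

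Several of these ideas have antecedents. The study of birational self-maps
of non-uniruled varieties as isomorphisms in codimension one, and of their
action on divisor classes, occurs in characteristic zero in \cite{Ha} and
\cite{PS}. Lemma \ref{poles} is modelled on Nakayama's bound for sections
with poles along the negative part of a Zariski decomposition
\cite[Chapter V]{N}. The use of polarizations to control fields of
definition goes back to Matsusaka \cite{Ma}. The lattices of Section
\ref{sec-height} are an algebraic version of the norms on pluricanonical
forms of Kontsevich--Soibelman and Temkin (\cite{KS}, \cite{Te}). Induction
through log canonical centres is used in \cite{F} and \cite{FG}.

\section{Preliminaries}\label{sec-prelim}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and
varieties are integral.

\begin{nota}
Let $X$ be a smooth projective variety of dimension $n$ over $k$, with
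function field $K$. We identify a prime divisor over $X$ with its normalized
valuation $v$, and write $k(v)$ for the residue field. It is
\emph{exceptional} if it is not a divisor on $X$.

A \emph{rational $m$-form} is an element $\omega$ of
$(\Omega^n_{K/k})^{\otimes m}$. Its order $\ord_v\omega$ is computed on any
normal model on which $v$ is a divisor. For $g\in\Bir(X)$ we define $gv$ by
$(gv)(f)=v(g^*f)$. Thus
\[
\ord_v(g^*\omega)=\ord_{gv}(\omega).
\]

Let $B$ be a $\mathbb Q$-divisor with $mB$ integral, and let $a(v;X,B)$
denote the discrepancy. If $H$ is a divisor on $X$ and $\omega$ is a rational
$m$-form lying in $H^0(X,m(K_X+B)+H)$, then
\begin{equation}\label{disc}
\ord_v\omega\geq m\,a(v;X,B)-v(H)\qquad\text{for every }v.
\end{equation}
\end{nota}

\begin{dfn}
A pair $(X,B)$ is \emph{simple} if $X$ is smooth and projective and
$B=\sum b_iB_i$, where the $B_i$ are disjoint smooth prime divisors and the
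$b_i$ are rational numbers with $0<b_i<1$. We allow $B=0$. We write
$\Bir(X,B)$ for the group of $g\in\Bir(X)$ with $gB_i=B_i$ for every $i$.

A \emph{standard space} of $(X,B)$ is either $H^0(X,m(K_X+B))$ with $m\geq1$
and $mB$ integral, or $H^0(X,(\Omega_X^1)^{\otimes r})$ with $r\geq1$.
\end{dfn}

A simple pair has $a(v;X,B)>0$ for every exceptional $v$
\cite[Corollary 2.31]{KM}. By \eqref{disc}, the space $H^0(X,m(K_X+B))$
therefore consists of the rational $m$-forms with $\ord_{B_i}\geq-mb_i$ for
all $i$, and with $\ord_v\geq0$ for every other divisor $v$ over $X$. So it
is stable under $\Bir(X,B)$. The same holds for
$H^0(X,(\Omega^1_X)^{\otimes r})$, because a birational self-map of $X$ is
defined in codimension one.

We first dispose of connected groups.

\begin{lem}\label{connected}
Let $(X,B)$ be a simple pair with $\kappa(K_X+B)\geq0$, and let $M$ be a
variety with a given birational map to $X$. Let $\bA$ be a smooth connected
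algebraic group acting on $M$, such that $\bA(k)$ embeds in $\Bir(X,B)$.
Then $\bA$ is an abelian variety, and $\bA(k)$ acts trivially on every
standard space of $(X,B)$.
\end{lem}

\begin{proof}
Suppose that $\bA$ is not an abelian variety. By Chevalley's theorem it has a
subgroup $C$ isomorphic to $\mathbb G_a$ or $\mathbb G_m$. By theorems of
Rosenlicht \cite{R}, a dense $C$-stable open subset of $M$ has a geometric
quotient $Z$, and the quotient map has a rational section since $C$ is
connected and solvable. Put $F=k(Z)$. The generic fibre is then the quotient
of $C_F$ by a finite subgroup scheme, so it is $\mathbb G_{a,F}$ or
$\mathbb G_{m,F}$. We regard it as an open subset of $\mathbb P^1_F$ with
complement contained in $\{0,\infty\}$. In particular $X$ is birational to
$Z\times\mathbb P^1$.

The infinite group $C(k)$ acts by translations on this open subset, and
fixes none of its closed points. Hence, if $B_i$ corresponds to a closed point
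of $\mathbb P^1_F$, that point is $0$ or $\infty$. Take
$0\neq\omega\in H^0(X,m(K_X+B))$ and write
$\omega=\theta^{\otimes m}\otimes\xi$, where $\theta$ is a rational top form
on $Z$ and $\xi$ is a rational section of
$\omega_{\mathbb P^1_F}^{\otimes m}$. Then $\xi$ has poles only at $0$ and
$\infty$, each of order less than $m$. This is impossible, as the divisor of
$\xi$ has degree $-2m$.

Now let $W$ be a standard space. Let $X^\circ\subseteq X\setminus\Supp B$ be
a dense open set which is identified with an open set of $M$. The dual of $W$
is spanned by coordinates of values at points of $X^\circ$. Hence the matrix
entries of $a^*|_W$ are regular functions of $a\in\bA$ near the identity, and
so everywhere by translation. They are constant, because $\bA$ is complete
and connected.
\end{proof}

Next we recall residues. Let $v$ be a divisor over $X$, with uniformizer $t$.
Choose $y_2,\dots,y_n$ in its valuation ring whose images form a separating
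transcendence basis of $k(v)$. A rational $m$-form with $\ord_v\omega\geq-m$
can be written $\omega=f(\dlog t\wedge dy_2\wedge\dots\wedge dy_n)^{\otimes m}$
with $v(f)\geq0$. Its Poincar\'e residue is
\[
\res_v\omega=\bar f\,(d\bar y_2\wedge\dots\wedge d\bar y_n)^{\otimes m}
\in(\Omega^{n-1}_{k(v)/k})^{\otimes m}.
\]
It is independent of the choices, and it vanishes if and only if
$\ord_v\omega>-m$.

\begin{lem}\label{types}
Let $D$ be a reduced simple normal crossing divisor on $X$, and fix $m\geq1$.
There are finitely many triples $(Y,D_Y,\varrho)$ with the following
properties.
\begin{enumerate}
\item $Y$ is smooth and projective of dimension $n-1$, and $D_Y$ is a reduced
simple normal crossing divisor on $Y$.
\item $\varrho\colon H^0(X,m(K_X+D))\to H^0(Y,m(K_Y+D_Y))$ is linear.
\item For every $v$ with $a(v;X,D)=-1$, one of the triples admits a
$k$-isomorphism $k(v)\simeq k(Y)$ under which $\res_v$ becomes $\varrho$.
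\end{enumerate}
\end{lem}

\begin{proof}
Let $a(v;X,D)=-1$. Blowing up the centre of $v$ repeatedly extracts $v$
\cite[Lemma 2.45]{KM}. At each stage the centre is a stratum of the
boundary, since otherwise the discrepancy would exceed $-1$. Thus the centre of
$v$ on $X$ is a stratum $S$, of codimension $c$ say, and $v$ is a monomial
valuation in local equations $x_1,\dots,x_c$ of the components of $D$ through
$S$.

Choose a basis $t,y_2,\dots,y_c$ of the group of Laurent monomials in the
$x_i$, with $v(t)=1$ and $v(y_i)=0$. Then $k(v)=k(S)(y_2,\dots,y_c)$ and
\[
\dlog x_1\wedge\dots\wedge\dlog x_c
=\pm\dlog t\wedge\dlog y_2\wedge\dots\wedge\dlog y_c .
\]
Let $D_S$ be the boundary of $S$, and let $\res_S$ be the iterated residue,
with values in $H^0(S,m(K_S+D_S))$. We obtain
\[
\res_v\omega
=\pm\res_S(\omega)\otimes(\dlog y_2\wedge\dots\wedge\dlog y_c)^{\otimes m},
\]
with a sign independent of $\omega$. So we take
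$Y=S\times(\mathbb P^1)^{c-1}$, with the boundary formed by $D_S$ and the toric
boundary. There are at most two triples for each $S$.
\end{proof}

\section{Contracted divisors and fields of definition}\label{sec-degree}

The aim of this section is the following bound on degrees.

\begin{thm}\label{degree}
Let $(X,B)$ be a simple pair with $\kappa(K_X+B)\geq0$, and let $W$ be a
standard space. There are a finitely generated subfield $k_0\subset k$, a model
of $(X,B)$ over $k_0$, and an integer $N$ with the following property. For
every $g\in\Bir(X,B)$, the linear map $g^*|_W$ is defined over an extension of
$k_0$ of degree at most $N$.
\end{thm}

\begin{nota}
In this section $G=\Bir(X,B)$ and $a(v)=a(v;X,B)$. We fix
$0\neq\omega\in H^0(X,m_0(K_X+B))$, with $m_0B$ integral. A prime divisor $E$
on $X$ is \emph{contractible} if $gE$ is exceptional for some $g\in G$.
\end{nota}

\begin{lem}\label{contractible}
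Every contractible divisor $E$ has $\ord_E\omega>0$, so there are only finitely
many. Let $\Gamma$ be their sum and let $U=X\setminus\Gamma$. Then $\Gamma$
contains no $B_i$, and every $g\in G$ restricts to an isomorphism between two
open subsets of $U$ whose complements in $U$ have codimension at least two.
\end{lem}

\begin{proof}
If $gE$ is exceptional, then \eqref{disc} gives
\[
\ord_E\omega=\ord_{gE}((g^{-1})^*\omega)\geq m_0\,a(gE)>0 .
\]
The $B_i$ are fixed by $G$, so they are not contractible. The prime divisors of
$U$ are exactly the valuations whose whole $G$-orbit consists of divisors on
$X$. Hence $G$ permutes them, which gives the last assertion.
\end{proof}

The open set $U$ need not be a big open subset of any obvious projective
variety. Nevertheless it behaves like one.

\begin{lem}\label{poles}
For each line bundle $L$ on $X$ there is an integer $j$ such that
\[
H^0(U,L\otimes Q)=H^0(X,L\otimes Q\otimes\cO_X(j\Gamma))
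\]
for all $Q\in\Pic^0(X)$.
\end{lem}

\begin{proof}
Choose a divisor $H$ such that $\cO_X(H)\otimes L^{-1}\otimes Q^{-1}$ is globally
generated for all $Q$. This bundle has a section which vanishes on no
component of $\Gamma$. Multiplying by it, we reduce to bounding the poles along
$\Gamma$ of the non-zero functions $f\in H^0(U,\cO_X(H))$.

For each component $E$ of $\Gamma$, fix $g_E\in G$ such that $v_E=g_EE$ is
exceptional, and put
\[
H_E=\sum_F (g_E^{-1}F)(H)\cdot F .
\]
Here $F$ runs over the prime divisors of $X$, and only finitely many terms are
non-zero. These data do not depend on $f$.

Let $t\geq0$ be the least integer such that
\[
\eta:=f\,\omega^{\otimes t}\in H^0(X,tm_0(K_X+B)+H).
\]
It exists because $\omega$ vanishes along every component of $\Gamma$. It is
enough to bound $t$, so assume $t>0$. By minimality, some component $E$ of
$\Gamma$ satisfies
\begin{equation}\label{upper}
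\ord_E\eta<\ord_E\omega-E(H).
\end{equation}

Put $\eta'=(g_E^{-1})^*\eta$. For each prime divisor $F$ on $X$ we have
$a(g_E^{-1}F)\geq a(F)$. Indeed, equality holds if $F$ is some $B_i$. Otherwise
$a(F)=0$ and $g_E^{-1}F$ is none of the $B_i$. Therefore \eqref{disc} gives
\[
\ord_F\eta'=\ord_{g_E^{-1}F}\eta\geq tm_0\,a(F)-(g_E^{-1}F)(H).
\]
This says that $\eta'\in H^0(X,tm_0(K_X+B)+H_E)$. A second application of
\eqref{disc} yields
\begin{equation}\label{lower}
\ord_E\eta=\ord_{v_E}\eta'\geq tm_0\,a(v_E)-v_E(H_E).
\end{equation}
Since $a(v_E)>0$, the inequalities \eqref{upper} and \eqref{lower} bound $t$.
\end{proof}

If $A$ is ample, the class of $g^*A$ modulo $\Pic^0(X)$ is defined over a field
independent of $g$. We have no such control of the line bundle itself. For this
reason we use all of its twists by $\Pic^0(X)$ at once.

\begin{proof}[Proof of Theorem \ref{degree}]
\setcounter{step}{0}
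\begin{step}
We construct projective models of a product $X\times P$.

Let $\mathrm{alb}\colon X\to\Alb(X)$ be the Albanese morphism, and let $P$ be the
dual of $\Alb(X)$. Let $\cP$ be the pull-back to $X\times P$ of the Poincar\'e
bundle. Then $b\mapsto\cP_b$ identifies $P(k)$ with $\Pic^0(X)$. For a line
bundle $L$ on $X$, put
\[
\cE_L=\pr_{2*}\big((\pr_1^*L\otimes\cP)|_{U\times P}\big).
\]
The order of a pole along a component of $\Gamma\times P$ can be read on a
general fibre $X\times\{b\}$. So Lemma \ref{poles} gives
$\cE_L=\pr_{2*}(\pr_1^*L(j\Gamma)\otimes\cP)$, and $\cE_L$ is coherent. If
$\cE_L\neq0$, evaluation defines a rational map
\[
\phi_L\colon X\times P\dashrightarrow\mathbb P_P(\cE_L).
\]
Let $M_L$ be the closure of its image.

Fix a line bundle $A$ such that all the $A\otimes\cP_b$ are very ample and have
no higher cohomology. Then $\phi_A$ identifies $U\times P$ with an open subset of
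$M_A$. Let $B_A\subset M_A$ be the reduced closure of
$(U\cap\Supp B)\times P$. Fix a line bundle $\Theta$ on $P$ such that
$h_A=\cO(1)\otimes\Theta$ is ample on $M_A$.

Let $\bH$ be the group scheme of automorphisms of $M_A$ which preserve $B_A$ and
the numerical class of $h_A$. It is of finite type, because the graphs of these
automorphisms have a fixed Hilbert polynomial. It may be non-reduced. Put
$\bA=(\bH^0)_{\mathrm{red}}$. This connected group preserves each component of
$B_A$, so $\bA(k)\subseteq\Bir(X\times P,B\times P)$. The pair
$(X\times P,B\times P)$ is simple, and its log canonical divisor has non-negative
Iitaka dimension. By Lemma \ref{connected}, $\bA(k)$ acts trivially on its standard
spaces. We define $N$ to be the length of the finite scheme $\bA\backslash\bH$.

Now choose a finitely generated subfield $k_0\subset k$ over which the following
are defined:
\begin{itemize}
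\item $X$, the components of $B$ and $\Gamma$, and $P$, $\cP$, $A$, $\Theta$,
$\bA$;
\item line bundles generating the N\'eron--Severi group of $X$;
\item all endomorphisms of the abelian variety $P$.
\end{itemize}
This is possible because the N\'eron--Severi group and $\operatorname{End}(P)$
are finitely generated. If $L$ is defined over $k_0$, then so are $\cE_L$,
$\phi_L$ and $M_L$, by flat base change. In particular $\bH$ is defined over
$k_0$.
\end{step}

\begin{step}
We turn a given $g\in G$ into an isomorphism between polarized varieties
defined over $k_0$.

By Lemma \ref{contractible}, $g$ acts on $\Pic(U)$. Since $\Pic(X)\to\Pic(U)$ is
surjective, we can write
\[
g^*(A|_U)\simeq(L\otimes\cP_{b_0})|_U,
\]
where $L$ is defined over $k_0$ and $b_0\in P(k)$. The map $g$ induces on
$\Alb(X)$ a group automorphism followed by a translation. Let $\beta$ be the
automorphism of $P$ dual to this group automorphism. It is defined over $k_0$.
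Put
\[
\tau(b)=\beta^{-1}(b-b_0),\qquad
\gamma=g\times\tau\in\Bir(X\times P,B\times P).
\]
The Poincar\'e bundle is additive in each variable. Hence, outside a closed
subset of $U\times P$ of codimension at least two,
\[
\gamma^*(\pr_1^*A\otimes\cP)\simeq\pr_1^*L\otimes\cP\otimes\pr_2^*Q
\]
for some $Q\in\Pic^0(P)$. Sections of line bundles extend across such subsets,
so $\tau^*\cE_A\simeq\cE_L\otimes Q$, compatibly with evaluation. We obtain an
isomorphism
\[
\bar\gamma\colon M_L\longrightarrow M_A,\qquad
\bar\gamma\circ\phi_L=\phi_A\circ\gamma .
\]
In particular $\phi_L\colon X\times P\dashrightarrow M_L$ is birational, and it is
a local isomorphism at the generic point of each $B_i\times P$. Let
$B_L\subset M_L$ be the reduced union of the transforms of these divisors. It is
defined over $k_0$, and $\bar\gamma(B_L)=B_A$. Moreover
$\bar\gamma^*h_A=\cO(1)\otimes Q\otimes\tau^*\Theta$ is numerically equivalent to
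\[
h=\cO(1)\otimes(\beta^{-1})^*\Theta,
\]
which is also defined over $k_0$.
\end{step}

\begin{step}
We bound the field of definition of $g^*|_W$.

Let $T$ be the $k_0$-scheme of isomorphisms $(M_L,B_L)\to(M_A,B_A)$ which pull
the numerical class of $h_A$ back to that of $h$. It has the $k$-point
$\bar\gamma$, so it is a torsor under $\bH$. After a finite extension of $k_0$,
the quotient $\bA\backslash T$ becomes $\bA\backslash\bH$. By descent it is a
finite $k_0$-scheme of length $N$. Therefore the image of $\bar\gamma$ in
$\bA\backslash T$ is defined over a subfield $k_1\subset k$ with
$[k_1:k_0]\leq N$.

Let $T_1$ be the fibre of $T$ over this $k_1$-point. It is an $\bA$-torsor over
$k_1$, so it is smooth. Hence it has a point $\delta$ over the separable closure
$k_1^{\mathrm s}\subset k$. Through $\phi_L$ and $\phi_A$, we regard points of
$T_1$ as birational self-maps of $X\times P$. Then $T_1(k)=\bA(k)\gamma$.

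Let $W'$ be the standard space of $(X\times P,B\times P)$ of the same kind and
degree as $W$. By Step 1, every point of $T_1(k)$ acts on $W'$ as $\gamma$ does.
This applies to $\delta$ and to all its conjugates over $k_1$. Thus
$\gamma^*|_{W'}$ is defined over $k_1^{\mathrm s}$ and is Galois invariant, so it
is defined over $k_1$.

If $W$ is a space of tensors, then $g^*|_W$ is the restriction of $\gamma^*$ to
$\pr_1^*W\subseteq W'$. If $W=H^0(X,m(K_X+B))$, then
$W'=W\otimes\theta^{\otimes m}$, where $\theta$ is an invariant volume form on
$P$ defined over $k_0$. We have $\tau^*\theta=\lambda\theta$ with
$\lambda\in k_0^\times$, because $\beta$ is defined over $k_0$. So $\gamma^*$ acts
as $\lambda^mg^*$. In both cases $g^*|_W$ is defined over $k_1$.\qedhere
\end{step}
\end{proof}

\section{Invariant lattices and heights}\label{sec-height}

We now show that a bound on degrees forces finiteness.

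\begin{thm}\label{height}
Let $X$ be a smooth projective variety over $k$, let $D$ be a reduced simple
normal crossing divisor, and let
$W\subseteq H^0(X,\Omega^1_X(\log D)^{\otimes r})$ be a subspace. Assume that
these are defined over a finitely generated subfield $k_0\subset k$, and fix
$N\geq1$. Then only finitely many elements of $\GL(W)$ satisfy both of the
following conditions.
\begin{enumerate}
\item The element is $g^*|_W$ for some $g\in\Bir(X)$ with $g^*W=W$.
\item It is defined over an extension of $k_0$ of degree at most $N$.
\end{enumerate}
\end{thm}

\begin{proof}
\setcounter{step}{0}
Condition (2) is preserved when $k_0$ is enlarged. So we may assume that the
finitely many choices made in Step 1 are defined over $k_0$.

\begin{step}
We fix coordinates and define the lattices.

Choose points $x_1,\dots,x_s\in(X\setminus D)(k)$, and linear forms $\ell_j$ on the
fibres of $(\Omega^1_X)^{\otimes r}$ at $x_j$, such that the functionals
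\[
\lambda_j(\omega)=\ell_j(\omega(x_j))
\]
form a basis of the dual of $W$. Let $\omega_1,\dots,\omega_s$ be the dual basis
of $W$. For each $j$, choose an affine neighbourhood of $x_j$ in $X\setminus D$
of the form
\begin{equation}\label{chart}
\Spec k_0[z_1,\dots,z_e]/(F_1,\dots,F_{e-n}),
\end{equation}
where $n=\dim X$, the point $x_j$ is the origin, and $F_i-z_i$ has only terms of
degree at least two.

By a \emph{symbol} we mean a rational tensor
$\dlog f_1\otimes\dots\otimes\dlog f_r$, where the $f_i$ are non-zero rational
functions. Since $df=f\dlog f$, there are finitely many symbols $\theta_\nu$ such
that each $\omega_i$ is locally on $X$ an $\cO_X$-linear combination of the
$\theta_\nu$.

Let $S$ be a normal projective variety over $\mathbb F_p$ with function field
$k_0$. Let $w$ be a prime divisor of $S$, with valuation ring $O_w\subset k_0$.
Let $k'$ be a finite extension of $k_0$, and let $O\subset k'$ be a valuation
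ring above $O_w$. It is a discrete valuation ring. Define
\[
\Lambda_O\subseteq W_{k'}
\]
to be the set of tensors which lie in the $R$-span of the symbols of $k'(X)$ for
every valuation ring $R$ of $k'(X)$ with $R\cap k'=O$. Automorphisms of
$k'(X)/k'$ permute these rings, and they permute the symbols. Hence $\Lambda_O$ is
stable under every birational self-map of $X_{k'}$ which preserves $W_{k'}$.
\end{step}

\begin{step}
There are non-zero $c_w\in O_w$, equal to $1$ for almost all $w$, such that
$c_w\omega_i\in\Lambda_O$ for all $i$, $k'$ and $O$.

Let $\mathcal X\to S$ be a projective morphism from an integral scheme, with
generic fibre $X_{k_0}$. Inside the constant sheaf of rational tensors, consider
\[
\mathcal G=\sum_\nu\cO_{\mathcal X}\theta_\nu
\quad\subseteq\quad
\mathcal G'=\mathcal G+\sum_i\cO_{\mathcal X}\omega_i .
\]
The coherent sheaf $\mathcal G'/\mathcal G$ vanishes on the generic fibre. So its
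restriction to $\mathcal X\times_S\Spec O_w$ is killed by some non-zero
$c_w\in O_w$, and is zero for almost all $w$. By properness, each ring $R$ as above
contains a local ring of $\mathcal X\times_S\Spec O_w$. Hence
$c_w\omega_i\in\sum_\nu R\theta_\nu$.
\end{step}

\begin{step}
There are non-zero $c'_w\in O_w$, equal to $1$ for almost all $w$, such that
$c'_w\lambda_j(\Lambda_O)\subseteq O$ for all $j$, $k'$ and $O$.

It is enough to treat one $j$ at a time. In the chart \eqref{chart}, substitute
$z=\pi u$ with $0\neq\pi\in O_w$, and put
\[
C=O_w[u_1,\dots,u_e]/\big(\pi^{-1}F_1(\pi u),\dots,\pi^{-1}F_{e-n}(\pi u)\big).
\]
If $w(\pi)$ is large, these equations have coefficients in $O_w$ and reduce to
$u_1,\dots,u_{e-n}$. Then $C$ is smooth over $O_w$, with geometrically integral
fibres. For almost all $w$ the latter already holds with $\pi=1$, by spreading
out, and we then take $\pi=1$.

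Put $C'=C\otimes_{O_w}O$ and let $\varpi$ be a uniformizer of $O$. The ideal
$\varpi C'$ is prime, so $R=C'_{(\varpi)}$ is a discrete valuation ring of $k'(X)$
with $R\cap k'=O$. Every non-zero element of $k'(X)$ is a power of $\varpi$ times
a unit of $R$. Differentials are taken over $k'$, so $d\varpi=0$. Therefore all
symbols lie in $\mathcal T\otimes_{C'}R$, where
$\mathcal T=(\Omega^1_{C'/O})^{\otimes r}$.

Let $\omega\in\Lambda_O$. It lies in $\mathcal T\otimes_{C'}R$ by the above, and in
$\mathcal T[1/\varpi]$ because it is regular on $X\setminus D$. The module
$\mathcal T$ is projective and $C'[1/\varpi]\cap R=C'$. Hence
$\omega\in\mathcal T$. Evaluating at $u=0$, we see that $\pi^r\omega(x_j)$ is an
$O$-linear combination of the tensors $dz_{i_1}\otimes\dots\otimes dz_{i_r}$. The
values of $\ell_j$ on these tensors are finitely many fixed elements of $k_0$. This
proves the claim.
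\end{step}

\begin{step}
We conclude by Northcott's argument.

Let $g^*|_W$ be defined over $k_1$, where $[k_1:k_0]\leq N$. The maps $g$ and
$g^{-1}$ are defined over a finitely generated $k_1$-subalgebra of $k$. Specializing
at a general closed point of its spectrum gives a birational self-map with the same
matrix on $W$, defined over a finite extension $k'$ of $k_1$. We may therefore assume
that $g$ itself is defined over $k'$.

Let $\mu=\lambda_j(g^*\omega_i)\in k_1$ be an entry of the matrix. By Steps 1 and 2,
$c_wg^*\omega_i\in\Lambda_O$. By Step 3, $c_wc'_w\mu\in O$. This holds for every $O$
above $O_w$, so $c_wc'_w\mu$ is integral over $O_w$. Consider the effective divisor
\[
\Sigma=\sum_w w(c_wc'_w)\cdot w
\]
on $S$, which does not depend on $g$. The minimal polynomial of $\mu$ over $k_0$ has
degree at most $N$, and its coefficients lie in $H^0(S,\cO_S(N\Sigma))$. This is a
finite-dimensional vector space over $\mathbb F_p$, hence a finite set. So there are
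only finitely many possible values of $\mu$.\qedhere
\end{step}
\end{proof}

\section{Proof of the main theorem}\label{sec-main}

We begin with simple pairs. The case $B=0$ of the next result contains Theorem
\ref{tensor}.

\begin{thm}\label{simple-case}
Let $(X,B)$ be a simple pair with $\kappa(K_X+B)\geq0$, and let $W$ be a standard
space. Then $\Bir(X,B)$ has finite image in $\GL(W)$.
\end{thm}

\begin{proof}
Put $D=\Supp B$ and $n=\dim X$. In every characteristic, antisymmetrization embeds
$\cO_X(K_X+D)$ in $\Omega^1_X(\log D)^{\otimes n}$, and it commutes with pull-back of
rational tensors. So in both cases $W$ is a subspace of
$H^0(X,\Omega^1_X(\log D)^{\otimes r})$ for some $r$. Now apply Theorems
\ref{degree} and \ref{height}.
\end{proof}

\begin{prop}\label{klt-case}
Theorem \ref{main} holds if $\ord_v\omega>-m$ for all $\omega\in V$ and all
divisors $v$ over $X$.
\end{prop}

\begin{proof}
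We may assume $V\neq0$. We have $V\subseteq H^0(X,m(K_X+\Delta))$ with
$\Delta=(1-\frac1m)D$. There is a sequence $X'\to X$ of blow-ups along intersections
of two boundary components, after which the positive part $\Delta'$ of the crepant
pull-back of $\Delta$ has smooth support. This is the argument of
\cite[Proposition 2.36]{KM}. Since we start from a simple normal crossing pair, it
works in every characteristic.

The pair $(X',\Delta')$ is simple and $V\subseteq H^0(X',m(K_{X'}+\Delta'))$. By
\eqref{disc}, the divisors over $X$ along which some element of $V$ has a pole are
among the components of $\Delta'$. Call them $B_i$, let $mb_i$ be the largest order
of such a pole along $B_i$, and put $B=\sum b_iB_i$. Then $(X',B)$ is simple and
\[
0\neq V\subseteq H^0(X',m(K_{X'}+B)).
\]
The stabilizer of $V$ permutes the $B_i$, so a subgroup of finite index lies in
$\Bir(X',B)$. Theorem \ref{simple-case} finishes the proof.
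\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n=\dim X$, the case $n=0$ being trivial. Let $G$ be the
stabilizer of $V$ in $\Bir(X)$. By \eqref{disc}, $\ord_v\omega\geq-m$ for all
$\omega\in V$ and all $v$. We call $v$ \emph{polar} if equality holds for some
$\omega\in V$. The group $G$ permutes the polar divisors. By Proposition
\ref{klt-case}, we may assume that there is at least one.

A polar divisor has $a(v;X,D)=-1$. We assign to it one of the triples which Lemma
\ref{types} provides, and call this its \emph{type}. There are finitely many types.
If $v$ and $v'$ have the same type, then some isomorphism $k(v)\simeq k(v')$ carries
$\res_v\omega$ to $\res_{v'}\omega$ for all $\omega\in V$.

\begin{case}
The map $\res_v$ is injective on $V$ for some polar divisor $v$.

Each $g\in G$ induces an isomorphism $g^*\colon k(gv)\to k(v)$, and
\[
\res_v(g^*\omega)=g^*(\res_{gv}\omega).
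\]
Suppose that $gv$ and $hv$ have the same type. Let
$\varphi\colon k(gv)\to k(hv)$ be an isomorphism which matches the residues. Then
$\psi=h^*\circ\varphi\circ(g^*)^{-1}$ is a $k$-automorphism of $k(v)$, and
\[
\psi(\res_v(g^*\omega))=\res_v(h^*\omega)\qquad\text{for all }\omega\in V.
\]
Let $(Y,D_Y,\varrho)$ be the type of $v$. We may view $\psi$ as a birational
self-map of $Y$ which preserves $\varrho(V)\subseteq H^0(Y,m(K_Y+D_Y))$. Under
$\varrho\colon V\simeq\varrho(V)$, it acts as $h^*\circ(g^*)^{-1}$. Since
$\dim Y=n-1$, the induction hypothesis puts this element in a finite subgroup of
$\GL(V)$ which is independent of $g$ and $h$. So the image of $G$ lies in finitely
many cosets of this subgroup, one for each type.
\end{case}

\begin{case}
The map $\res_v$ has a non-zero kernel on $V$ for every polar divisor $v$.

This kernel depends only on the type of $v$. Let $j$ be the number of types which
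occur, and let $V^j$ be the span of the products of $j$ elements of $V$. Put
\[
V'=\{\eta\in V^j\mid\ord_v\eta>-jm\text{ for every divisor }v\text{ over }X\}.
\]
Choose a non-zero element of the kernel for each type. The product $\eta_0$ of these
elements lies in $V'$, so $V'\neq0$.

Both $V'\subseteq H^0(X,jm(K_X+D))$ and
$V'\cdot V\subseteq H^0(X,(j+1)m(K_X+D))$ are stable under $G$, and both satisfy the
hypothesis of Proposition \ref{klt-case}. Hence a subgroup of finite index in $G$
acts trivially on both. An element of this subgroup fixes $\eta_0$, and it fixes
$\eta_0\omega$ for every $\omega\in V$. So it fixes every $\omega\in V$.\qedhere
\end{case}
\end{proof}

\begin{rem}
The bound on the poles cannot be relaxed. The form $dx$ on $\mathbb P^1$ has a double
pole, and $\mathbb G_m$ acts faithfully on the line which it spans.
\end{rem}

\section{Canonical rings and $B$-representations}\label{sec-app}

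It remains to deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor-NU}]
The canonical ring embeds in a polynomial ring $k(X)[t]$, so its field of fractions
is finitely generated over $k$. Hence this field is generated by the spaces
$H^0(X,mK_X)$ for finitely many $m$. By Theorem \ref{main} with $D=0$, a subgroup of
finite index in $\Bir(X)$ acts trivially on these spaces. It then acts trivially on
the field of fractions, and so on the ring.
\end{proof}

In particular, a subgroup of finite index in $\Bir(X)$ acts trivially on the image of
every pluricanonical map of $X$.

Recall that $g\in\Bir(X)$ is \emph{$B$-birational} for $(X,\Delta)$ if there are a
normal variety $Z$ and proper birational morphisms $q_1,q_2\colon Z\to X$ such that
\[
q_2=g\circ q_1,\qquad q_1^*(K_X+\Delta)=q_2^*(K_X+\Delta).
\]
In the second equality, the canonical divisors on $X$ are the push-forwards of one
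canonical divisor on $Z$. Such a map preserves $H^0(X,m(K_X+\Delta))$, regarded as a
space of rational $m$-forms.

\begin{proof}[Proof of Corollary \ref{cor-B}]
Let $X'\to X$ be a projective log resolution. In dimension at most three it exists by
\cite{CP} and \cite{Cu}. Let $D$ be the reduced divisor on $X'$ formed by the
exceptional divisors and the strict transform of $\Supp\Delta$. Since $(X,\Delta)$ is
log canonical,
\[
V=H^0(X,m(K_X+\Delta))\subseteq H^0(X',m(K_{X'}+D)).
\]
Every $B$-birational self-map stabilizes $V$, so Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{KM}

\bibitem[CP]{CP}
V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in
positive characteristic I, II}, J. Algebra \textbf{320} (2008) and \textbf{321}
(2009).

\bibitem[Cu]{Cu}
S.~D.~Cutkosky, \emph{Resolution of singularities for 3-folds in positive
characteristic}, Amer. J. Math. \textbf{131} (2009).

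\bibitem[F]{F}
O.~Fujino, \emph{Abundance theorem for semi log canonical threefolds}, Duke Math. J.
\textbf{102} (2000).

\bibitem[FG]{FG}
O.~Fujino and Y.~Gongyo, \emph{Log pluricanonical representations and the abundance
conjecture}, Compos. Math. \textbf{150} (2014).

\bibitem[G]{G}
Y.~Gongyo, \emph{Abundance theorem for numerically trivial log canonical divisors of
semi-log canonical pairs}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[HX]{HX}
C.~D.~Hacon and C.~Xu, \emph{On finiteness of $B$-representations and semi-log
canonical abundance}, in Minimal models and extremal rays, Adv. Stud. Pure Math.
\textbf{70} (2016).

\bibitem[Ha]{Ha}
M.~Hanamura, \emph{Structure of birational automorphism groups I: non-uniruled
varieties}, Invent. Math. \textbf{93} (1988).

\bibitem[KM]{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge
Tracts in Math. \textbf{134}, 1998.

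\bibitem[KS]{KS}
M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic
spaces}, in The unity of mathematics, Progr. Math. \textbf{244} (2006).

\bibitem[Ma]{Ma}
T.~Matsusaka, \emph{Polarized varieties, fields of moduli and generalized Kummer
varieties of polarized abelian varieties}, Amer. J. Math. \textbf{80} (1958).

\bibitem[NU]{NU}
I.~Nakamura and K.~Ueno, \emph{An addition formula for Kodaira dimensions of analytic
fibre bundles whose fibre are Moi\v sezon manifolds}, J. Math. Soc. Japan \textbf{25}
(1973).

\bibitem[N]{N}
N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14},
2004.

\bibitem[P]{P}
Q.~Posva, \emph{Gluing theory for slc surfaces and threefolds in positive
characteristic}, arXiv preprint.

\bibitem[PS]{PS}
Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for groups of birational
selfmaps}, Compos. Math. \textbf{150} (2014).

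\bibitem[R]{R}
M.~Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math.
\textbf{78} (1956); \emph{A remark on quotient spaces}, An. Acad. Brasil. Ci.
\textbf{35} (1963).

\bibitem[Ta]{Ta}
H.~Tanaka, \emph{Abundance theorem for semi log canonical surfaces in positive
characteristic}, Osaka J. Math. \textbf{53} (2016).

\bibitem[Te]{Te}
M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces},
in Nonarchimedean and tropical geometry, Simons Symposia, Springer, 2016.

\bibitem[U]{U}
K.~Ueno, \emph{Classification theory of algebraic varieties and compact complex
spaces}, Lecture Notes in Math. \textbf{439}, 1975.

\end{thebibliography}

\end{document}
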